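# Ilyashenko's simultaneous uniformization conjecture fails on $\mathbb C^2$ and $\mathbb P^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The simultaneous uniformization conjecture asks whether the leaves of a generic foliation of $\mathbb C^2$ or $\mathbb P^2$ that meet a transversal disc can be uniformized holomorphically in the transversal parameter. We disprove it in every degree $d\ge2$: there are open sets of foliations of $\mathbb C^2$ and of $\mathbb P^2$ for which no transversal disc, however small, admits such a uniformization. The same holds for a Baire generic entire vector field on $\mathbb C^2$, and for a random polynomial vector field with probability tending to $1$ as the degree grows.

## 1. Introduction

### Setting

We use three spaces of vector fields.

- $\mathcal E$ is the space of entire vector fields on $\mathbb C^2$, with the compact-open topology.
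- $\mathcal A_d\subset\mathcal E$ is the space of polynomial vector fields of degree at most $d$.
- $\mathcal X_d=H^0(\mathbb P^2,T\mathbb P^2\otimes\mathcal O(d-1))$. Its elements with isolated zeros, up to scalars, are the foliations of $\mathbb P^2$ of degree $d$. It contains $\mathcal A_d$ as the subspace of fields tangent to the line at infinity $L_\infty$.

Leaves are taken in the complement of the zeros. For $X\in\mathcal A_d$, the leaf through a point of $\mathbb C^2$ is the same whether $X$ is viewed in $\mathcal E$ or in $\mathcal X_d$.

A *transversal disc* is a holomorphic map $s$ from a simply connected plane domain $\Delta$ that is everywhere transverse to the leaves. Its *tube* (also called skew cylinder or universal covering manifold) is the union of the universal covers of the leaves, based at the points $s(t)$. It is a complex surface fibred over $\Delta$; see [I1], [Br] and §2.

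A *uniformization* of $s$ is a holomorphic map from the tube to $\mathbb P^1$ that is injective on each fibre. Equivalently, it is a fibre-preserving embedding of the tube in $\Delta\times\mathbb P^1$. It is *planar* if it omits $\infty$. A vector field is **nowhere uniformizable** if no transversal disc has a uniformization.

### Previous results

Uniformizations exist for smooth families of compact curves (Bers [B]), for families with one nodal fibre (Ilyashenko [I2]), and for Stein tubes with fibres $\mathbb C$ (Nishino [N]). Ilyashenko conjectured that they exist in general. He showed that, under additional continuity and boundedness assumptions, they would imply the persistence of complex limit cycles [I4].

Glutsyuk [G1] gave a counterexample on a specially constructed algebraic surface. In [G2] he obtained a nowhere uniformizable foliation, again on a specially constructed affine surface. He asked [G1, Question 1] whether even one nonuniformizable tube exists on $\mathbb C^2$ or $\mathbb P^2$, either for a polynomial fibration or for a vector field. Shcherbakov [S] records the conjecture as open for generic foliations of $\mathbb C^2$ and $\mathbb P^2$.

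The closest result on $\mathbb P^2$ that I know is due to Deroin and Guillot [DG]: a foliation of degree at least $2$ with nondegenerate singularities has no strongly uniformizable foliated projective structure. Such a structure is single-valued on the ambient manifold. As they point out, its existence is a stronger requirement than Ilyashenko's, so their theorem does not decide the conjecture.

### New results

**Theorem A.** *For every $d\ge2$ there is an open subset of $\mathcal X_d$, meeting $\mathcal A_d$, all of whose elements are nowhere uniformizable.*

So the conjecture and its local version fail on both $\mathbb C^2$ and $\mathbb P^2$, whether "generic" means dense, residual or of full measure. The bound $d\ge2$ is sharp: in degree $1$ the flow is complete, and its time is a uniformization.

In large degree, nowhere uniformizability is the rule.

**Theorem B.**

1. *The nowhere uniformizable fields form a residual subset of $\mathcal E$.*
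2. *Let $a_{ij},b_{ij}$ be independent standard complex Gaussians, and let*
$$Z_d=\sum_{i+j\le d}\sqrt{\frac{d!}{i!\,j!\,(d-i-j)!}}\;x^iy^j\,(a_{ij}\partial_x+b_{ij}\partial_y)$$
*be the Kostlan random field of degree $d$. The probability that $Z_d$ is nowhere uniformizable tends to $1$ as $d\to\infty$.*

The next theorem answers both parts of Glutsyuk's question.

**Theorem C.**

1. *Let*
$$X_0=4(x^2-1)\,\partial_x+(x+y)^2\,\partial_y .$$
*There is $M\ge2$ such that, for all large $Y>0$, the disc $\{|x|<M,\ y=Y\}$ has no uniformization.*
2. *There is a polynomial $H$ on $\mathbb C^2$ with $H(x,0)=x$ such that the disc $\{|x|<1,\ y=0\}$ has no uniformization for the foliation $H=\mathrm{const}$.*

The version of the conjecture with domains in $\mathbb C$ fails on a Zariski open set in every degree.

**Theorem D.** *Let $d\ge2$, and let $X\in\mathcal A_d$ have top-degree part $P_d\partial_x+Q_d\partial_y$. Suppose that $P_d,Q_d$ are coprime and that $xQ_d-yP_d$ has $d+1$ distinct linear factors. Then some embedded transversal disc has no planar uniformization.*

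I do not prove that nowhere uniformizable fields are dense in $\mathcal A_d$ for fixed $d$.

### Method

The field $X_0$ has a radial singular point at infinity, lying on three invariant lines: $x=1$, $x=-1$ and $L_\infty$. Each line contains exactly one further zero. It therefore carries a parabolic leaf, on which a uniformization is unique up to Möbius maps. Averaging Schwarzian derivatives around the radial point turns these three rigid structures into an interpolation problem. That problem has no solution, because the three further zeros are not collinear.

The obstruction survives perturbation. A perturbation of the radial point contracts the obstructed disc onto a single leaf, and the holonomy at infinity spreads the obstruction to all leaves.

Several ingredients are borrowed. The use of Schwarzians on parabolic leaves comes from [G1], and the use of an attracting cycle from [G2]. Lemma 1 adapts a normal families argument of [IS], using leafwise metrics in the spirit of [LN]. Section 4 uses a renormalization of Ilyashenko [I3] and is related to the robust density arguments of [LR].

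## 2. Limits of tubes, and traps

### Univalent functions

Write $\{f,\tau\}$ for the Schwarzian derivative. It vanishes on Möbius maps and satisfies
$$\{f,\tau\}=\{f,\sigma\}\,(d\sigma/d\tau)^2+\{\sigma,\tau\}.\tag{1}$$
We use three classical facts [P] about an injective meromorphic function $f$ on $|\tau|<r$.

- **(U1)** $|\{f,\tau\}(0)|\le6/r^2$.
- **(U2)** If $f=1/\tau+O(\tau)$, then $f$ takes every value of modulus greater than $2/r$.
- **(U3)** If $f$ has no pole, then $|f''(0)/f'(0)|\le4/r$.

We also need the following observation.

- **(A)** Suppose an annulus is embedded in a leaf in $\mathbb C^2$, and $\oint x\,dy\ne0$ around its core. Then the universal cover of the annulus embeds in the universal cover of the leaf.

Indeed, $x\,dy$ is closed on the leaf, so no nonzero power of the core is null-homotopic there.

### A model of the tube

We give the leaves a conformal metric. For $X\in\mathcal E$, declare $\|X\|^2=1+|X|^2$, where $|\cdot|$ is the Euclidean norm. For $X\in\mathcal X_d$, view $X$ as a bundle map $\mathcal O(1-d)\to T\mathbb P^2$ and use the Fubini–Study metric of $\mathcal O(1-d)$. In an affine chart this reads $\|X\|^2=(1+|x|^2+|y|^2)^{d-1}$.

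In the time coordinate $\tau$ of a local generator, either metric is $e^\varphi|d\tau|^2$ with $\varphi$ subharmonic. So its curvature is nonpositive.

Both metrics are complete. A unit-speed leafwise path has bounded ambient speed, so in bounded time it stays in a compact set. There its ambient speed is at most a constant times its distance to the zeros of $X$. By Gronwall's inequality it stays away from the zeros.

Let $s:\Delta\to\mathbb C^2$ be a transversal disc, and put
$$\Pi_X(t,w)=\exp_{s(t)}\big(wX(s(t))\big),\qquad (t,w)\in\Delta\times\mathbb C,$$
where $\exp$ is the Riemannian exponential map of the leaf. By the Cartan–Hadamard theorem, $\Pi_X(t,\cdot)$ is the universal covering of the leaf through $s(t)$. Since holonomy maps are locally invertible, $\Pi_X$ is a local diffeomorphism.

Thus the tube is $\Delta\times\mathbb C$, with the complex structure pulled back by $\Pi_X$. If $X_n\to X$, then $\Pi_{X_n}\to\Pi_X$ smoothly on compact sets.

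**Lemma 1.** *Let $X_n\to X$ in $\mathcal E$ or in $\mathcal X_d$. Let $s:\Delta\to\mathbb C^2$ be transversal to $X$, and let $\Delta_n$ be subdiscs increasing to $\Delta$. Suppose each $s|_{\Delta_n}$ is transversal to $X_n$ and has a uniformization for $X_n$. Then $s$ has a uniformization for $X$. The same holds for planar uniformizations.*

*Proof.* Regard the uniformizations $f_n$ as functions on $\Delta_n\times\mathbb C$. Near $w=0$, let $\tau_n$ be the time of $X_n$ measured from $s(t)$. Composing with a Möbius map that depends holomorphically on $t$, we arrange that $f_n=1/\tau_n+O(\tau_n)$.

Let $t$ range over a compact set. For small $r>0$ and large $n$, the discs $|\tau_n|<r$ are embedded in the fibres. By (U2) and injectivity, $|f_n|\le2/r$ on the rest of each fibre. Hence $(f_n)$ is locally bounded off $\{w=0\}$. By the maximum principle, $(f_n-1/\tau_n)$ is locally bounded near $\{w=0\}$.

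Apply Montel's theorem in the converging local charts $\Pi_{X_n}$. A subsequence converges to a holomorphic map $f$ from the tube of $X$ to $\mathbb P^1$. On each fibre $f$ has a simple pole at $w=0$, so it is nonconstant. The plaques of $X_n$ converge to those of $X$, so Hurwitz's theorem shows that $f$ is injective on each fibre.

In the planar case, the normalized $f_n$ omits on the fibre over $t$ a value $b_n(t)$ that is holomorphic in $t$. By (U2), $(b_n)$ is locally bounded. Pass to a limit $b$. By Hurwitz's theorem $f$ omits $b$, and $1/(f-b)$ is a planar uniformization. ∎

Lemma 1 has two consequences. A nonuniformizable disc contains a relatively compact nonuniformizable subdisc. Such a subdisc remains nonuniformizable for all nearby vector fields. Both statements also hold for planar uniformizations.

### Bad points and traps

A *holonomy map* $h:T\to T'$ between transversal discs is a map given by a continuous family of leafwise paths from $z$ to $h(z)$. These paths identify the tube of $T$ with the pullback under $h$ of the tube of $T'$. So if $T'$ has a uniformization, then so does $T$.

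Call a regular point *bad* if no transversal disc through it has a uniformization. By the previous paragraph, **the bad set is a union of leaves and is closed in the regular set**. A field is nowhere uniformizable exactly when all its regular points are bad.

**Definition.** A *trap* is a closed embedded transversal disc $\overline T\subset\mathbb C^2$, whose interior $T$ has no uniformization, together with a holonomy map $h:\overline T\to T$ along paths in $\mathbb C^2$.

**Lemma 2.** *The map $h$ of a trap has a unique fixed point, which is attracting and bad. A trap persists under small perturbations in $\mathcal E$ or $\mathcal X_d$, and its fixed point moves continuously.*

*Proof.* By the Schwarz lemma, the iterates $h^n$ converge uniformly to an attracting fixed point. If a small disc around this point had a uniformization, pulling it back by $h^n$ would give one of $T$. Persistence follows from Lemma 1 and the continuous dependence of holonomy on the field. ∎

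## 3. The quadratic field

### Proof of Theorem C(1)

Put $v=1/y$ and $\tau=\log v$. The leaves of $X_0$ satisfy
$$\frac{dx}{dv}=-\frac{4(x^2-1)}{(1+xv)^2}.\tag{2}$$
This equation is regular at $v=0$. Let
$$x=\xi(t,v)=t-4(t^2-1)v+O(v^2)$$
be its solution with $\xi(t,0)=t$. Over a small punctured disc in $v$, its graph is an annulus in a leaf $L_t$. Around this annulus,
$$\oint x\,dy=8\pi i\,(t^2-1).\tag{3}$$
For $t=\pm1$, the leaf $L_t$ is the punctured line $\{x=t,\ y\ne-t\}$. For other $t$, observation (A) applies. In all cases, therefore, the half-plane in $\tau$ covering the annulus embeds in the universal cover of $L_t$.

We will use the following immediate computation:
$$\sigma=\tau+\mathrm{const}+cv+O(v^2)\quad\Longrightarrow\quad\{\sigma,\tau\}=cv+O(v^2).\tag{4}$$

**Step 1: the leaves $L_t$ for large $t$.** Put
$$\zeta=\frac{x}{y-x}=\frac{xv}{1-xv},\qquad\sigma=\log\zeta .$$
Along $X_0$ we have $\dot\zeta=-x-4\zeta(1+\zeta)/x$. So on $L_t$ the function $p=x/t$ satisfies
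$$\frac{dp}{d\zeta}=-\frac{4p\,(p^2-t^{-2})}{p^2+4t^{-2}\zeta(1+\zeta)},\qquad p(0)=1 .$$
As $t\to\infty$, the solution exists on arbitrarily large discs and converges locally uniformly to $e^{-4\zeta}$. This has two consequences.

(i) Given $R>1$, for all large $|t|$ the leaf $L_t$ contains an embedded annulus parametrized by $0<|\zeta|<R$. It avoids the zeros of $X_0$ because $|x|>1$ on it. By (3) and (A), the half-plane $\operatorname{Re}\sigma<\log R$ embeds in the universal cover of $L_t$.

(ii) On $|\zeta|<1$ we have $tv=\zeta/((1+\zeta)p)\to\zeta e^{4\zeta}/(1+\zeta)$. So there are absolute constants $\rho,C>0$ such that, for all large $|t|$, the function $\zeta$ is univalent in $v$ on $|v|<2\rho/|t|$, and there
$$|\zeta|<1,\qquad|d\sigma/d\tau|^2\le C .$$

The expansion of $\xi$ gives
$$\sigma=\tau+\log t+(-3t+4/t)\,v+O(v^2).\tag{5}$$

Choose $R$ with $6C/(\rho\log^2R)\le\frac12$. Then choose $N\ge3$ so that (i) and (ii) hold for $|t|=N$, and set $M=N+2$. Finally choose $r>0$ so that $\xi$ is holomorphic, with $|\xi|<M$ and $1+\xi v\ne0$, on $\{|t|<N+1,\ |v|<r\}$.

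Let $Y>\max(M,1/r,N/\rho)$. The disc $T=\{|x|<M,\ y=Y\}$ is transversal to $X_0$, because $x+y\ne0$ on it. Suppose that $T$ has a uniformization $f$.

**Step 2: averaging.** For $|t|<N+1$, take the fibre over $(\xi(t,1/Y),Y)\in T$. Restrict $f$ to the half-plane $\operatorname{Re}\tau<\log r$ in this fibre, with base point $\tau_0=-\log Y$. The Schwarzian $Q(t,\tau)=\{f,\tau\}$ is holomorphic in both variables. By (U1) it is bounded on $\operatorname{Re}\tau=\tau_0$, uniformly in $t$. Hence the holomorphic functions
$$a_n(t)=\frac1{2\pi in}\int_{\tau_0}^{\tau_0+2\pi in}Q(t,\tau)\,e^{-\tau}\,d\tau$$
are uniformly bounded. A subsequence converges to a holomorphic function $a$ on $|t|<N+1$.

**Step 3: the values at $t=\pm1$.** Here the universal cover of $L_t$ is the whole plane of the coordinate
$$-\log(y+t)=\tau-tv+O(v^2).$$
Being injective, $f$ is a Möbius function of this coordinate. By (1) and (4), $Q$ is a holomorphic function of $v$, equal to $-tv+O(v^2)$. Therefore
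$$a(1)=-1,\qquad a(-1)=1.\tag{6}$$

**Step 4: the values on $|t|=N$.** By (i) and (ii), $f$ is univalent in $\tau$ on $\operatorname{Re}\tau<\log(2\rho/N)$. By (U1), $Q$ is bounded on the strip $\tau_0\le\operatorname{Re}\tau\le\log(\rho/N)$. By Cauchy's theorem, moving the segment of integration to the line $\operatorname{Re}\tau=\log(\rho/N)$ changes $a_n(t)$ by $O(1/n)$. So it does not change $a(t)$.

On this line $\operatorname{Re}\sigma<0$, so (i) and (U1) give $|\{f,\sigma\}|\le6/\log^2R$. By (1) and (ii),
$$\big|Q-\{\sigma,\tau\}\big|\,|e^{-\tau}|\le\frac{6C}{\log^2R}\cdot\frac N\rho\le\frac N2 .$$
By (4) and (5), the mean of $\{\sigma,\tau\}e^{-\tau}$ on the line is $-3t+4/t$. Thus
$$|a(t)+3t|\le N/2+4/N\le N\qquad(|t|=N).\tag{7}$$

**Step 5: the contradiction.** The function
$$\frac{a(t)-a(-t)}{2t}+3$$
is holomorphic on $|t|<N+1$. By (7) its modulus is at most $1$ on $|t|=N$. By (6) it equals $2$ at $t=1$. This contradicts the maximum principle. ∎

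### A quadratic trap

**Proposition 3.** *For all small $\eta>0$, the field $X_0+i\eta\,xy\,\partial_x\in\mathcal A_2$ has a trap.*

*Proof.* Let $h_\varepsilon$ be the holonomy of $X_0+\varepsilon xy\,\partial_x$ over the circle $y=Ye^{i\theta}$. It is the time-$2\pi$ map of
$$\frac{dx}{d\theta}=i\,\frac{\varepsilon x+4(x^2-1)v}{(1+xv)^2},\qquad v=e^{-i\theta}/Y .$$
As $Y\to\infty$, we have $h_\varepsilon(x)\to e^{2\pi i\varepsilon}x$ uniformly for $|x|\le M$ and $|\varepsilon|\le1$. For large $Y$ the map $h_0$ is the identity, because (2) is regular at $v=0$.

Fix a large $Y$ for which Theorem C(1) holds. The Schwarz lemma in the variable $\varepsilon$ gives
$$|h_\varepsilon(x)-e^{2\pi i\varepsilon}x|\le|\varepsilon|\qquad(|x|\le M,\ |\varepsilon|\le 1).$$
For $\varepsilon=i\eta$ with $\eta>0$ small, it follows that $|h_\varepsilon(x)|\le Me^{-2\pi\eta}+\eta<M$. So $h_\varepsilon$ maps $\overline T$ into $T$. By Lemma 1, $T$ still has no uniformization when $\eta$ is small. ∎

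## 4. Proof of Theorem A

We use the density theorem of Khudai-Verenov [KV] and Ilyashenko [I3]; see also [IY, §§25, 28].

**Density theorem.** *For $d\ge2$, Lebesgue almost every $X\in\mathcal A_d$ has the following properties.*

- *It has finitely many zeros on $\mathbb P^2$.*
- *The multipliers of the holonomy group of the leaf at infinity form a dense subgroup of $\mathbb C^*$.*
- *Every leaf in $\mathbb C^2$ is dense.*

Call such a field *typical*. By Lemma 2, a typical field with a trap is nowhere uniformizable. We show that this conclusion is stable, even under perturbations that destroy the invariant line.

**Proposition 4.** *If $X\in\mathcal A_d$ is typical and has a trap, then every $X'\in\mathcal X_d$ close to $X$ is nowhere uniformizable.*

*Proof.* Take a small transversal $\Sigma$ at a regular point of $L_\infty$. Choose a coordinate $z$ on it in which some holonomy map of $L_\infty$ is $g_0(z)=\mu z$, with $0<|\mu|<1$. Scale $z$ so that $\Sigma\supset\{|z|\le2\}$.

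For any holonomy germ $g$ of $L_\infty$, the maps $g_0^{-n}\circ g\circ g_0^n$ converge to $z\mapsto g'(0)z$. The multipliers are dense. So every map $z\mapsto\alpha z$ with $|\alpha-1|<\frac12$ is a uniform limit, on $|z|\le1$, of holonomy maps of $X$.

**Step 1: a persistent open set of bad points.** The leaf through the fixed point of the trap is dense, so it meets $\Sigma$ at a point $z_*$ with $0<|z_*|<\frac12$. Write $D_r=\{|z-z_*|<r\}$. Transport a high iterate of the trap map along this leaf. For some $r<|z_*|/10$, we obtain a holonomy map $k$ on $D_{4r}$ with
$$k(z_*)=z_*,\qquad 0<|k'|\le\tfrac18 .$$

For $b\in\overline D_r$, the map $(b/z_*)\,k$ sends $D_r$ onto a neighbourhood of $b$. Finitely many of these neighbourhoods cover $\overline D_r$. Approximate the corresponding linear factors by holonomy maps. This gives holonomy maps $\phi_1,\dots,\phi_m$ on $D_{4r}$ such that
$$\phi_j(\overline D_{2r})\subset D_{2r},\qquad|\phi_j'|<\tfrac12\ \text{ on }\overline D_{2r},\qquad\overline D_r\subset\bigcup_j\phi_j(D_r).\tag{8}$$

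These conditions are stable under small perturbations. So (8) holds for the corresponding holonomy maps of every $X'$ close to $X$. By Lemma 2, $X'$ also has a bad point $z'\in D_r$.

By (8), for every $n$ each $b\in D_r$ can be written as $\phi_{j_1}\circ\dots\circ\phi_{j_n}(b_n)$ with $b_n\in D_r$. The point $\phi_{j_1}\circ\dots\circ\phi_{j_n}(z')$ is bad and lies within $2^{1-n}r$ of $b$. The bad set is closed, so all of $D_r$ is bad for $X'$.

**Step 2: all of $\{|z|\le1\}$ is bad.** Let $A=\{|\mu|/2\le|z|\le1\}\subset\Sigma$. This is a compact subset of $\mathbb C^2$. By density of leaves, each point of $A$ is joined to $D_r$ by a leafwise path of $X$. This condition is open in the pair (point, field). By compactness, all of $A$ is bad for every $X'$ close to $X$.

For such $X'$, the continuation of $g_0$ is a contraction of $\{|z|\le1\}$, with a fixed point $z_0$. Its image contains $\{|z|\le|\mu|/2\}$. Taking successive preimages carries every point $z\ne z_0$ of the closed unit disc into $A$. So all these points are bad. By closedness, $z_0$ is bad too.

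**Step 3: every leaf meets $\{|z|<1\}$.** Let $B$ be a union of small open balls, with disjoint closures, centred at the zeros of $X$. Each point of $\mathbb P^2\setminus B$ is joined to $\{|z|<1\}$ by a leafwise path of $X$, either by density or along $L_\infty$. By compactness, the same holds for every $X'$ close to $X$.

No leaf of $X'$ is contained in $B$. Otherwise a local generator of $X'$ would have a bounded nonconstant entire trajectory. Hence every leaf of $X'$ is bad. ∎

By Proposition 3 and Lemma 2, the fields with a trap form a nonempty open subset of $\mathcal A_d$ for each $d\ge2$. This subset contains a typical field. Proposition 4 now proves Theorem A. ∎

## 5. Proof of Theorem B

Let $\mathcal T\subset\mathcal E$ be the set of fields with a trap. It is open and nonempty. It is invariant under translations and dilations of $\mathbb C^2$, and under multiplication by nowhere vanishing entire functions.

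**Part (1).** We first show that $\mathcal T$ is dense. Fix $X_*\in\mathcal T$. There are a closed ball $B$ and $\delta>0$ such that every entire field $\delta$-close to $X_*$ on $B$ belongs to $\mathcal T$.

Let $X\in\mathcal E$, and let $B'$ be any closed ball. After translating $X_*$, we may assume $B\cap B'=\emptyset$. The union of two disjoint closed balls is polynomially convex. By the Oka–Weil theorem, there are polynomial fields arbitrarily close to $X$ on $B'$ and to $X_*$ on $B$. So $\mathcal T$ is dense.

For an open ball $V$, let $\mathcal T_V$ be the set of fields having a trap whose fixed point lies on a leaf that meets $V$. By Lemma 2 this set is open. It contains every typical polynomial field in $\mathcal T$, so it is dense.

Intersect the sets $\mathcal T_V$ over a countable base of balls. A field in the intersection has a dense bad set. Hence all its regular points are bad.

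**Part (2).** The field $W_d(z)=Z_d(z/\sqrt d)$, $z\in\mathbb C^2$, defines a dilate of the foliation of $Z_d$. It is obtained from
$$W=\sum_{i,j\ge0}\frac{x^iy^j}{\sqrt{i!\,j!}}\,(a_{ij}\partial_x+b_{ij}\partial_y)$$
by multiplying the terms of degree $k\le d$ by $\big(d!/((d-k)!\,d^k)\big)^{1/2}$ and deleting the other terms. These factors are at most $1$ and tend to $1$ as $d\to\infty$. Almost surely the series for $W$ converges absolutely on every polydisc. So $W_d\to W$ in $\mathcal E$ almost surely.

We claim that $W\in\mathcal T$ almost surely. The law of $W$ has full support in $\mathcal E$. Indeed, finitely many coefficients lie near any prescribed values with positive probability, and a distant tail is independently small on a given ball with positive probability. Hence $\Pr(W\in\mathcal T)>0$.

The two components of $W$ are independent Gaussian entire functions with covariance $e^{\langle z,z'\rangle}$. For $c\in\mathbb C^2$, put
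$$W^c(z)=e^{-\langle z,c\rangle-|c|^2/2}\,W(z+c).$$
This field has the same covariance as $W$, hence the same law. The covariance between corresponding components of $W^c(z)$ and $W(z')$ is
$$\exp\big(\langle z+c,z'\rangle-\langle z,c\rangle-|c|^2/2\big),$$
which tends to $0$ as $c\to\infty$. So $(W^c,W)$ converges in law to a pair of independent copies of $W$.

The marginal laws do not depend on $c$. Approximating the indicator of $\mathcal T$ in $L^1$ by bounded continuous functions therefore gives
$$\Pr(W^c\in\mathcal T,\ W\in\mathcal T)\longrightarrow\Pr(W\in\mathcal T)^2 .$$
By the invariance of $\mathcal T$, the left side equals $\Pr(W\in\mathcal T)$. This probability is positive, so it is $1$.

Since $\mathcal T$ is open, almost surely $Z_d$ has a trap for all large $d$. Almost surely every $Z_d$ with $d\ge2$ is also typical. By Proposition 4, almost surely $Z_d$ is nowhere uniformizable for all large $d$. This implies (2). ∎

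## 6. Proof of Theorem C(2)

Put $P(x)=(1-(4x)^7)^2$. It has seven double roots $x_1,\dots,x_7$ of modulus $\frac14$, and $P(0)=1$. Let $R=2e^5$, and let $\mathbb A=\{1/R\le|y-2|\le R\}$. For small $\varepsilon>0$, consider the rational function
$$H_0=x-\frac{\varepsilon\,y\,P(x)}{y-2}.$$
The equation $H_0=0$ has a simple solution
$$x=\varphi(y)=\frac{\varepsilon y}{y-2}+O(\varepsilon^2)$$
on a neighbourhood of $\mathbb A$, and $\varphi(0)=0$. Around the core of $\mathbb A$,
$$\oint\varphi\,dy=4\pi i\varepsilon+O(\varepsilon^2)\ne0 .$$

Let $K_1$ be the closed unit bidisc, and let $K_2$ be the graph of $\varphi$ over $\mathbb A$. Fix $\varepsilon$ so small that, in addition, $|H_0-x|<\frac14$ on $K_1$ and $|x(y/2)^3|\le\frac18$ on $K_2$.

The polynomial hull of $K_1\cup K_2$ contains no point $(x_0,2)$. There are two cases.

- If $P(x_0)=0$, use $x(y/2)^3$. It has modulus $\frac14$ at the point and at most $\frac18$ on $K_1\cup K_2$.
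- If $P(x_0)\ne0$, use $\big(x(y-2)-\varepsilon yP(x)\big)(y/2)^m$. It vanishes on $K_2$, tends to $0$ uniformly on $K_1$ as $m\to\infty$, and equals $-2\varepsilon P(x_0)$ at the point.

By the Oka–Weil theorem, $1/(y-2)$ is a uniform limit of polynomials $G(x,y)$ on a fixed neighbourhood of $K_1\cup K_2$. For a sufficiently good approximation, put
$$H=x-\varepsilon\,y\,P(x)\,G(x,y).$$
Then $H(x,0)=x$, and the following hold.

(a) For $|t|\le\frac12$, the leaf through $(t,0)$ contains a graph over $|y|<1$ passing through that point. This follows from Rouché's theorem.

(b) Each line $x=x_j$ is a whole leaf. Indeed $H=x_j$ and $\partial_xH=1$ on it, because $x_j$ is a double root of $P$.

(c) The leaf through $(0,0)$ contains a graph over $\mathbb A$ passing through that point, and $\oint x\,dy\ne0$ around its core.

Suppose $f$ is a uniformization, and let $S(t)$ be the value of $\{f,y\}$ at the base point $(t,0)$. By (a) and (U1), $|S|\le6$ on $|t|\le\frac12$. By (b), $S(x_j)=0$ for all $j$. Jensen's inequality gives
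$$|S(0)|\le6\cdot2^{-7}<0.05 .$$

Now put $\sigma=\log(y-2)$. By (c) and (A), $f$ is univalent on the strip $|\operatorname{Re}\sigma|<\log R$ in the fibre over $0$. The base point is at distance $5$ from the boundary of this strip. At $y=0$ we have $\{\sigma,y\}=\frac18$ and $(d\sigma/dy)^2=\frac14$. So (1) and (U1) give
$$\big|S(0)-\tfrac18\big|\le\tfrac14\cdot\tfrac6{25}=0.06 .$$
The two estimates are incompatible. ∎

The level curves of $H$ define a foliation of $\mathbb P^2$ with $L_\infty$ invariant, and the tube is unchanged. So Theorem 1 of [G1] holds with $S=\mathbb C^2$ and with $S=\mathbb P^2$.

## 7. Proof of Theorem D

Let $X^h=P_d\partial_x+Q_d\partial_y$. The fields $\lambda^{-d}X(\lambda\,\cdot)$ define dilates of the foliation of $X$, and they converge to $X^h$ as $\lambda\to\infty$. By Lemma 1, it suffices to find an injective transversal $s:\mathbb C\to\mathbb C^2$ for $X^h$ that has no planar uniformization.

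After a linear change of coordinates, $x$ does not divide $xQ_d-yP_d$. Put
$$z=y/x,\qquad q(z)=P_d(1,z),\qquad p(z)=Q_d(1,z)-zP_d(1,z).$$
Then $p$ has degree $d+1$ and simple roots $z_j$, and $q(z_j)\ne0$. On $x\ne0$, in the coordinates $(x,z)$, the foliation is generated by
$$V=x^{1-d}X^h=p(z)\,\partial_z+q(z)\,x\,\partial_x .$$
The lines $z=z_j$, with the origin removed, are leaves. By homogeneity, $z$ maps every other leaf onto $\mathbb P^1\setminus\{z_j\}$ as an unbranched covering.

Choose a polynomial $m$ with $e^{m(z_j)}=q(z_j)$ for all $j$. Let $k$ be a primitive of the entire function $(q-e^m)/p$. Then $V(\log x-k(z))=e^{m(z)}\ne0$. Hence
$$s(t)=e^{k(t)}(1,t),\qquad t\in\mathbb C,$$
is an injective transversal.

Suppose $f$ is a planar uniformization of $s$. The function
$$E(t)=\frac{V^2f}{Vf}(s(t))$$
is entire. The fibre over $z_j$ is the whole time plane of $V$. There $f$ is entire and injective, hence affine. So $E(z_j)=0$ for all $j$, and $E/p$ is entire.

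Let $\zeta=1/z$, and choose $\delta>0$ so that the disc $|\zeta|<\delta$ contains no $z_j$. For $|t|>2/\delta$, this disc lifts univalently to the fibre over $t$, through the base point. By (U3), $|f_{\zeta\zeta}/f_\zeta|\le8/\delta$ at the base point. With derivatives taken along the leaf, we obtain
$$\frac{E(t)}{p(t)}=\frac{p'(t)}{p(t)}+\frac{f_{zz}}{f_z}=\frac{p'(t)}{p(t)}-\frac2t-\frac1{t^2}\,\frac{f_{\zeta\zeta}}{f_\zeta}=\frac{d-1}t+O(t^{-2}).$$
An entire function that tends to $0$ at infinity vanishes identically. This contradicts $d\ge2$. ∎
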